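\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HL}{\mathcal{E}}
\newcommand{\area}{\mathsf{area}}
\newcommand{\dinv}{\mathsf{dinv}}
\newcommand{\inv}{\mathsf{inv}}
\newcommand{\ov}{\mathsf{ov}}
\newcommand{\ml}{\mathsf{ml}}
\newcommand{\ret}{\mathsf{ret}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\pp}[1]{\langle #1\rangle}
\newcommand{\qbin}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}

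\begin{document}

\title{Joint symmetry of the $q,t$-Catalan polynomials of the sweep map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Armstrong, Loehr and Warrington used the sweep map to attach a $q,t$-Catalan
polynomial to every rational slope and every endpoint, and conjectured that
all of these polynomials are symmetric in $q$ and $t$. We prove this
conjecture, together with a refinement for labeled paths. The proof writes the
generating function as a trace on nonsymmetric Hall--Littlewood polynomials,
turns the trace into a constant term in two sets of variables, and shows that
the antisymmetrized integrand is symmetric in $q$ and $t$. Using the
compositional shuffle theorem, we also prove the conjectures of the same
authors on $q,t$-rectangle numbers.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This paper proves that the area of a Dyck path and the area of its image under
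a sweep map have a symmetric joint distribution, whatever the slope and the
endpoint. Fix integers $r$ and $s$, and give the letters $\N$ and $\E$ the
weights $r$ and $s$. We view a word $w$ in these letters as a path of north and
east steps. The \emph{level} of the step $w_i$ is the total weight of
$w_1\cdots w_i$. The \emph{sweep map} $\sw_{r,s}$, written $\sw^-_{r,s}$
in~\cite{ALW}, lists the steps of levels $-1,-2,\ldots$ and then those of
levels $\ldots,2,1,0$, reading each level from right to left. Let
$\D_{r,s}(a,b)$ be the set of \emph{Dyck words}: those with $a$ north steps,
$b$ east steps and no negative level. Let $\area(w)$ count the pairs in which
an $\E$ precedes an $\N$, and put
\[
 C_{r,s,a,b}(q,t)=\sum_{w\in\D_{r,s}(a,b)}q^{\area(w)}t^{\area(\sw_{r,s}(w))}.
\]
For example, with $(r,s)=(2,-1)$ the word $\mathrm{NENNEE}$ has levels
$2,1,3,5,4,3$ and sweeps to $\mathrm{NEENNE}$. It contributes $q^2t^4$ to
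\[
 C_{2,-1,3,3}=q^5+q^4t+q^3t^2+q^2t^3+qt^4+t^5+q^4t^2+q^3t^3+q^2t^4.
\]
Our main result is Conjecture~6.3 of Armstrong, Loehr and
Warrington~\cite{ALW}.

\begin{theorem}\label{thm:main}
For all $r,s\in\Z$ and all $a,b\geq0$, we have
$C_{r,s,a,b}(q,t)=C_{r,s,a,b}(t,q)$.
\end{theorem}

The symmetry persists when the east steps are labeled
(Theorem~\ref{thm:labeled}).

Thomas and Williams~\cite{TW} proved that sweep maps are bijective, which was
the central conjecture of~\cite{ALW}. This gives the case $t=1$ of
Theorem~\ref{thm:main}. Joint symmetry was known when the endpoint is close to
the boundary line. Take $r>0>s$. Garsia and Haglund~\cite{GH} settled the
classical case, and Mellit's theorem~\cite{Mel} settles $ra+sb=0$. The shuffle
theorem of Blasiak, Haiman, Morse, Pun and Seelinger~\cite{BHMPS} covers
$0\leq ra+sb<r-s$, the range in which the paths fill a triangle. Beyond this
range they fill a trapezoid, as in Loehr's work on integer slopes~\cite{Loehr}.
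Loehr and Warrington~\cite{LW} related the trapezoids of slope one to their
formula for $\nabla s_\lambda$, which has since been proved~\cite{dens}. We
know of no earlier result for a general slope and endpoint. Bijective proofs of
the classical case were found recently~\cite{BHLY,Haw}; our proof is not
bijective.

The remaining conjectures in~\cite[\S6]{ALW} concern all paths in a rectangle.
Let $a,b\geq1$, and use the weights $(r,s)=(b,-a)$. Let $\ml(w)$ be the least
level in $w$, let $\area^*(w)=\area(w)+\ml(w)$, and put
\[
 S_{a,b}(q,t)=\sum_w q^{\area^*(w)}t^{\area^*(\sw_{b,-a}(w))},
\]
summed over all words with $a$ north steps and $b$ east steps. We write
$[n]_q=(1-q^n)/(1-q)$.

\begin{theorem}\label{thm:rect}
Let $d=\gcd(a,b)$, $a'=a/d$ and $b'=b/d$. Then:
\begin{itemize}
\item[(a)] $S_{a,b}(q,t)=S_{a,b}(t,q)$;
\item[(b)] if $b=ka$, then
$(qt)^{ka(a-1)/2}S_{a,b}(1/q,1/t)
=(-1)^{a-1}(k+1)\langle\nabla^kp_a,s_{(1^a)}\rangle$;
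\item[(c)] $\displaystyle q^{(ab-a-b+d)/2}S_{a,b}(q,1/q)
=\frac{a'+b'}{[a'+b']_{q^d}}\qbin{a+b}{a}{q}$.
\end{itemize}
\end{theorem}

This gives Conjectures~6.4--6.8 of~\cite{ALW}. The square case of (a) and (b)
is due to Can and Loehr~\cite{CL}. We derive Theorem~\ref{thm:rect} from
Mellit's theorem by comparing closed walks that have the same steps and
different starting points. Qiu and Zhang~\cite{QZ} make a comparison of this
kind for a different statistic on rectangular paths.

The proof of Theorem~\ref{thm:main} does not assume any shuffle theorem, but it
borrows two methods. The use of nonsymmetric Hall--Littlewood polynomials and
their Cauchy kernel follows~\cite{BHMPS}. What a trapezoid needs in addition is
a second kernel, given in Lemma~\ref{lem:insert}. The resulting integrand is
not visibly symmetric in $q$ and $t$. We prove that it becomes so after
antisymmetrization, using wheel conditions and degree bounds as in the theory
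of shuffle algebras~\cite{FHHSY,Neg}. The presence of two sets of variables was
suggested by the quiver for the blown-up plane in~\cite{NY}.

Section~\ref{sec:words} passes to irrational slopes and states the labeled
theorem. Section~\ref{sec:HL} develops the Hall--Littlewood identities, and
Section~\ref{sec:trace} combines them into a constant term formula.
Section~\ref{sec:sym} proves the symmetry. Section~\ref{sec:rect} treats the
rectangle numbers.

\section{Words, Labels, and Columns}
\label{sec:words}

\subsection{Irrational Slopes and Labels}

Let $m>0$ be irrational, and give $\N$ and $\E$ the weights $m$ and $-1$. The
steps of a word now have distinct levels. Let $\D_m(a,b)$ be the set of Dyck
words for these weights. For any word $w$, let $\sigma(w)$ count the pairs
consisting of an east step and a north step of lower level. This is the area of
the word obtained by sorting the steps of $w$ by decreasing level.

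A \textbf{labeling} $\ell$ of $w$ assigns to each east step a label in
$\{1,\ldots,k\}$, weakly decreasing along each run of consecutive east steps.
Let $X^\ell$ be the product of the variables $X_{\ell(e)}$ over the east steps
$e$. Let $\inv(w,\ell)$ count the pairs of east steps whose levels differ by
less than $1$ and in which the lower step has the strictly larger label. Define
\[
 F_{m,a,b}(X;q,t)=\sum_{w\in\D_m(a,b)}\ \sum_\ell
 q^{\area(w)}t^{\sigma(w)+\inv(w,\ell)}X^\ell .
\]
For a fixed word, the sum over labelings is an LLT polynomial~\cite{LLT} times
a monomial in $q$ and $t$.

\begin{theorem}\label{thm:labeled}
For every irrational $m>0$, all $a,k\geq1$ and all $b\geq0$, we have
$F_{m,a,b}(X;q,t)=F_{m,a,b}(X;t,q)$.
\end{theorem}

\begin{example}
If $2<m<3$ and $a=b=2$, the Dyck words are $\mathrm{NNEE}$, $\mathrm{NENE}$ and
$\mathrm{NEEN}$. They contribute $t^2s_2$, $qt(s_2+s_{11})$ and $q^2s_2$.
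\end{example}

\begin{proof}[Proof that Theorem~\ref{thm:labeled} implies Theorem~\ref{thm:main}]
If $ab=0$ or $ra+sb<0$, then $C_{r,s,a,b}$ is $0$ or $1$. If $r,s\geq0$, every
word is a Dyck word and the sweep map is reversal, which is an involution. If
$r<0<s$, exchanging the two letters gives
$C_{r,s,a,b}(q,t)=(qt)^{ab}C_{s,r,b,a}(1/q,1/t)$. So we may assume $r>0>s$.

Choose an irrational $m$ slightly larger than $-r/s$. Then
$\D_m(a,b)=\D_{r,s}(a,b)$, and strict inequalities between levels are
preserved. Of two steps with the same $(r,s)$-level, the later one now has the
higher level. Hence $\sigma(w)=\area(\sw_{r,s}(w))$ for Dyck words $w$. Take
$k=1$ and $X_1=1$.
\end{proof}

\subsection{Columns}

For $x\in\R$ put $\pp{x}=\max(\fl{x},0)$. A real vector is \textbf{generic} if
no two of its entries differ by an integer. We write $u\leq g$ if all entries
of $g-u$ are nonnegative integers. In that case the closed interval $[u_i,g_i]$
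is the $i$th \textbf{column}; it may be a single point. We cut it into
$g_i-u_i$ closed unit intervals, called \textbf{cells}. For generic $u\leq g$,
let $\ov(u,g)$ count the pairs $(c,j)$ such that $c$ is a cell of some column
$i<j$ and $c$ meets column $j$.

Let $[u_i,g_i]$ be a column and $[v,v']$ an interval, with neither $v-u_i$ nor
$g_i-v'$ a positive integer. Then $\pp{v-u_i}-\pp{v-g_i}$ cells lie entirely
below $v$, and $\pp{g_i-v'}-\pp{u_i-v'}$ cells lie entirely above $v'$. So the
number of cells meeting $[v,v']$ is
\begin{equation}\label{eq:meet}
 (g_i-u_i)-\pp{v-u_i}+\pp{v-g_i}-\pp{g_i-v'}+\pp{u_i-v'}.
\end{equation}

Fix $m$, $a$ and $b$, and put
\[
 n=a-1,\qquad L=am-b,\qquad A=\sum_{j=1}^n\fl{jm}.
\]
We assume $L>0$, since otherwise $\D_m(a,b)$ is empty. The north steps of a
word $w\in\D_m(a,b)$ start at levels $h_0=0,h_1,\ldots,h_n$, where
$h_j\in jm+\Z$. Define generic vectors, indexed from $0$ to $n$, by
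\begin{equation}\label{eq:ug}
 u=(h_1,\ldots,h_n,L),\qquad g=(m,h_1+m,\ldots,h_n+m).
\end{equation}
The cells of column $i$ are the intervals of levels crossed by the east steps
between north steps $i$ and $i+1$ (after north step $n$, if $i=n$). Conversely,
positive numbers $h_j\in jm+\Z$ come from a word in $\D_m(a,b)$ exactly when
$u\leq g$.

Let $\dinv(w)$ count the pairs of an east step and a later north step whose
closed intervals of levels meet.

\begin{lemma}\label{lem:stats}
For $w\in\D_m(a,b)$,
\[
 A-\area(w)=\sum_{j=1}^n\fl{h_j},\qquad
 A-\sigma(w)=\ov(u,g)+\sum_{j=1}^n\pp{L-h_j}.
\]
If $L<m+1$, then also $A-\sigma(w)=\dinv(w)$.
\end{lemma}

\begin{proof}
North step $j$ is preceded by $jm-h_j$ east steps, which gives the first
formula. Put
\[
 U=\sum_{0\leq i,j\leq n}\pp{u_i-g_j},\qquad
 H=\sum_{1\leq i,j\leq n}\pp{h_i-h_j}.
\]
Counting the cells entirely above each $g_j$ gives
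$\sigma(w)=\sum_{i,j}\pp{g_i-g_j}-U=\sum_j\fl{h_j}+H-U$. Thus
$A-\sigma(w)=\area(w)+U-H$.

Now sum \eqref{eq:meet} over $0\leq i<j\leq n$ with $[v,v']=[u_j,g_j]$. The
first terms sum to $\area(w)$, and the third and fifth sum to $U$. The second
and fourth sum to $-H-\sum_{j\geq1}\pp{L-h_j}$. This gives the second formula.

With $[v,v']=[h_j,g_j]$ the sum is $\dinv(w)$. The second and fourth terms now
sum to $-H$, and the third and fifth to $U-\sum_{j\geq0}\pp{L-g_j}$. The last
sum vanishes if $L<m+1$.
\end{proof}

\section{Hall--Littlewood Polynomials with Real Exponents}
\label{sec:HL}

In this section $t$ is a real number with $0<t<1$.

\subsection{Definition}

Let $s_i$ exchange the $i$th and $(i+1)$st variables, or entries of a vector,
and write $v=z_i/z_{i+1}$. The Demazure--Lusztig operators on Laurent
polynomials are
\[
 T_i=1+\frac{1-tv}{1-v}(s_i-1),\qquad
 T_i^-=T_i-(1-t)=\frac{1-tv}{1-v}s_i-\frac{1-t}{1-v}.
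\]
The $T_i$ satisfy the braid relations and $T_iT_i^-=t$~\cite{Lus}, and they
commute with multiplication by symmetric polynomials.

Real exponents, as in~\cite{SSV}, combine $T_i$ and $T_i^-$ into one operator.
On the span of the monomials $z^h$ with $h\in\R^n$ generic, define
\begin{equation}\label{eq:tau}
 \tau_iz^h=z^{s_ih}\Bigl(1+(1-t)\frac{v-v^{\fl{h_i-h_{i+1}}+1}}{1-v}\Bigr).
\end{equation}
For generic $c\in[0,1)^n$ and a Laurent polynomial $f$, this says
\begin{equation}\label{eq:tauT}
 \tau_i(z^cf)=
 \begin{cases}
  z^{s_ic}\,T_if&\text{if }c_i>c_{i+1},\\
  z^{s_ic}\,T_i^-f&\text{if }c_i<c_{i+1}.
 \end{cases}
\end{equation}
Hence $\tau_i^2=t$. The $\tau_i$ also satisfy the braid relations. Indeed, let
$U_c$ be the product of the $T_i$ along a reduced word leading from the
decreasing arrangement of $c$ to $c$. Then $\tau_i$ sends $z^cU_cf$ to
$z^{s_ic}U_{s_ic}f$, times $t$ if $c_i<c_{i+1}$. The total power of $t$ along a
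reduced word depends only on which pairs of entries are exchanged.

We may therefore define $\HL_h$, for generic $h$, by
\[
 \HL_h=z^h\ \text{ if }h_1>\cdots>h_n,\qquad
 \HL_{s_ih}=\tau_i\HL_h\ \text{ if }h_i>h_{i+1}.
\]
If $h_i<h_{i+1}$, then $\tau_i\HL_h=t\HL_{s_ih}$. We write
$\HL_h=z^c\HL^\circ_h$, where $c$ is the vector of fractional parts of $h$. The
Laurent polynomials $\HL^\circ_h$ are, up to conventions, the twisted
nonsymmetric Hall--Littlewood polynomials of~\cite{BHMPS}.

\begin{lemma}\label{lem:basic}
Let $h\in\R^n$ be generic.
\begin{itemize}
\item[(a)] Adding $\gamma\in\R$ to every entry of $h$ multiplies $\HL_h$ by
$(z_1\cdots z_n)^\gamma$.
\item[(b)] If $h_n$ is the least entry, then
$\HL_h=\HL_{(h_1,\ldots,h_{n-1})}z_n^{h_n}$.
\item[(c)] If $h_j-h_i<1$ for all $i<j$, then $\HL_h=z^h$.
\item[(d)] The $\HL_{h'}$ with $h'\in h+\Z^n$ form a homogeneous basis of the
span of the $z^{h'}$. The same holds when $h'$ is restricted to have positive
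entries.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from the definition. Part (c) holds because
$\tau_iz^h=z^{s_ih}$ when $0<h_i-h_{i+1}<1$. By \eqref{eq:tau}, every monomial
in $\tau_iz^h$ other than $z^{s_ih}$ replaces the exponents $h_i,h_{i+1}$ by
two numbers strictly between them with the same sum. By induction, $\HL_h$ is
$z^h$ plus a combination of monomials $z^{h'}$ of the same degree, where
$h'\in h+\Z^n$ has smaller Euclidean norm than $h$ and $\min h'\geq\min h$.
This proves (d).
\end{proof}

\subsection{The Pieri Rule}

The next lemma is a form of the known connection between these polynomials and
LLT polynomials~\cite{BHMPS}.

\begin{lemma}\label{lem:pieri}
For generic $u$, as power series in $X$,
\[
 \prod_i\frac1{1-Xz_i}\cdot\HL_u
 =\sum_{g\geq u}X^{\sum_i(g_i-u_i)}\,t^{\ov(u,g)}\HL_g .
\]
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1.} Let $1_I$ be the indicator vector of a set $I$. We
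claim that
\begin{equation}\label{eq:epieri}
 \prod_i(1-Xz_i)\cdot\HL_u=\sum_I(-X)^{|I|}t^{\epsilon(u,I)}\HL_{u+1_I},
\end{equation}
where $\epsilon(u,I)$ counts the pairs $i<j$ with $i\in I$, $j\notin I$ and
$0<u_j-u_i<1$. For decreasing $u$ this is Lemma~\ref{lem:basic}(c). For general
$u$, apply the $\tau_i$ along a reduced word. The pairs that get exchanged are
those that end in positions $i<j$ with $u_i<u_j$. Such an exchange contributes
a factor $t$ exactly when $(u+1_I)_i>(u+1_I)_j$. This proves the claim.

\medskip\noindent\textbf{Step 2.} It now suffices to show that the operator
defined by the right side of the lemma is a left inverse of
\eqref{eq:epieri}. That is, for $u\leq g$ with $J=\{i:u_i<g_i\}$ nonempty, we
need
\[
 \sum_{I\subseteq J}(-1)^{|I|}t^{\epsilon(u,I)+\ov(u+1_I,g)}=0.
\]
Let $k\in J$ minimize $u_k$, and add $k$ to a set $I\subseteq J\setminus\{k\}$.
Then $\epsilon$ grows by the number of $j>k$ with $j\notin I$ and
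$0<u_j-u_k<1$. Column $k$ loses the cell $[u_k,u_k+1]$. Any column starting
below $u_k$ is a single point, so the later columns met by this cell are
exactly those $j$. Every cell of another column has its top above $u_k+1$, so
whether it meets column $k$ is unchanged. The exponent of $t$ is therefore
unchanged, and the terms cancel in pairs.
\end{proof}

\subsection{Deleting and Inserting an Entry}

Let $\CT_x$ denote the average over the torus $|x_j|=1$. Put
$\Delta_t(x)=\prod_{i<j}(1-tx_i/x_j)$ and $\Delta=\Delta_1$. We use the kernels
\begin{align*}
 K(x;y)&=\frac{\Delta(x)}{\Delta_t(x)}\,
   \frac{\prod_{i<j}(1-ty_i/x_j)}{\prod_{i\leq j}(1-y_i/x_j)}
   &&(0\leq i,j\leq n),\\
 J_n(x;y)&=\frac{\Delta(x)\Delta_t(y)\prod_{j}\bigl((1-t)x_j/y_j\bigr)}
   {\prod_{i\leq j}(1-y_i/x_j)\prod_{i\geq j}(1-tx_j/y_i)}
   &&(1\leq i\leq n+1,\ 1\leq j\leq n).
\end{align*}
For a Laurent polynomial $f(x)$ in the appropriate variables, define
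\[
 \mathsf Pf=\CT_xfK\quad(|y_i|<1),\qquad
 \mathsf I_nf=\CT_xfJ_n\quad(t<|y_i|<1).
\]
The kernel $K$ comes from the nonsymmetric Cauchy identity~\cite{MN,BHMPS}. We
will often use that the average of $\phi(x_1)/(1-y_1/x_1)$ over $|x_1|=1$ is
$\phi(y_1)$ when $\phi$ is regular on the closed unit disk.

\begin{lemma}\label{lem:commute}
The operator $\mathsf P$ commutes with $T_0,\ldots,T_{n-1}$, and $\mathsf I_n$
commutes with $T_1,\ldots,T_{n-1}$.
\end{lemma}

\begin{proof}
Rename the indices $i,i+1$ as $1,2$. Each kernel has the form
$\kappa W(1-x_1/x_2)/(1-tx_1/x_2)$. Here $W$ is regular on the torus and
symmetric both in $x_1,x_2$ and in $y_1,y_2$, and
\begin{align*}
 \kappa&=(1-ty_1/x_2)(1-y_2/x_1)&&\text{for }K,\\
 \kappa&=(1-tx_1/x_2)(1-ty_1/y_2)(1-y_2/x_1)(1-tx_2/y_1)&&\text{for }J_n.
\end{align*}
Write $T^x,s^x$ and $T^y$ for the operators acting on $x$ and on $y$. The image
of $(T^x-1)f$ is
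\[
 \CT_x(s^xf-f)\kappa W=\CT_xf\,(s^x\kappa-\kappa)W
 =\CT_xf\,\bigl((T^x-1)\kappa\bigr)W\,\frac{1-x_1/x_2}{1-tx_1/x_2}.
\]
So it is enough to check that $(T^x-1)\kappa=(T^y-1)\kappa$. In the first case
both sides equal $R=(x_2-tx_1)(y_2-ty_1)/(x_1x_2)$. In the second case both
equal
\[
 \frac{R}{y_1y_2}\Bigl((1+t)(tx_1x_2+y_1y_2)-t(x_1+x_2)(y_1+y_2)\Bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:delete}
Let $h=(h_0,\ldots,h_n)$ be generic with $h_0\in\Z$. Then
\[
 (\mathsf P\HL_h^\circ)\big|_{y_0=0}=
 \begin{cases}
  \HL^\circ_{(h_1,\ldots,h_n)}(y_1,\ldots,y_n)
    &\text{if }h_0=0\text{ and }h_1,\ldots,h_n>0,\\
  0&\text{otherwise.}
 \end{cases}
\]
\end{lemma}

\begin{proof}
\noindent\textbf{Step 1.} For any generic $h$, the operator $\mathsf P$ fixes
$\HL_h^\circ$ if all entries are nonnegative, and kills it otherwise. By
Lemma~\ref{lem:commute} and \eqref{eq:tauT}, we may assume that $h$ is
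decreasing, so that $\HL_h^\circ=x^{\fl h}$. If $h_n<0$, the integrand is
regular for $|x_n|\geq1$ and vanishes at $x_n=\infty$, so its average is zero.
Otherwise, averaging over $x_0$ sets $x_0=y_0$. All factors of $K$ involving
$y_0$ then cancel, leaving the kernel in the remaining variables. Induction
gives $y^{\fl h}$.

\medskip\noindent\textbf{Step 2.} Now let all entries be nonnegative and
$h_0\in\Z$. Setting $y_0=0$ commutes with $T_1,\ldots,T_{n-1}$, so we may
assume $h_1>\cdots>h_n$. Let the decreasing arrangement of $h$ be
$\lambda=(h_1,\ldots,h_p,h_0,h_{p+1},\ldots,h_n)$. Since $h_0$ has the least
fractional part, \eqref{eq:tauT} gives
$\HL_h^\circ=T_0T_1\cdots T_{p-1}y^{\fl\lambda}$. For a polynomial $f$, the
polynomials $T_if$ and $s_if$ agree at $y_i=0$. Thus setting $y_0=0$ in
$\HL_h^\circ$ gives $0^{h_0}y_1^{\fl{h_1}}\cdots y_n^{\fl{h_n}}$, as required.
\end{proof}

The next operator inserts an entry that need not be the least one. The power of
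$t$ that it produces is the correction term in Lemma~\ref{lem:stats}.

\begin{lemma}\label{lem:insert}
If $(h,0)=(h_1,\ldots,h_n,0)$ is generic, then
$\mathsf I_n\HL_h^\circ=t^{\sum_j\pp{-h_j}}\HL^\circ_{(h,0)}$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. By
Lemma~\ref{lem:commute} and \eqref{eq:tauT}, we may assume that $h$ is
decreasing.

\medskip\noindent\textbf{Case 1: $h_n>0$.} Averaging $x^{\fl h}J_n$ over $x_1$
sets $x_1=y_1$. The factors of $J_n$ involving $y_1$ cancel and leave
$J_{n-1}(x_2,\ldots,x_n;y_2,\ldots,y_{n+1})$. Repeating this gives $y^{\fl h}$,
which is $\HL^\circ_{(h,0)}$.

\medskip\noindent\textbf{Case 2: $h_n<0$.} Put $e=\fl{h_n}$, so that
$\pp{-h_n}=-e-1$, and put $v=y_n/y_{n+1}$. We may assume $v\neq1$. As a
function of $x_n$, the product $x_n^eJ_n$ vanishes at infinity. Its only poles
in $|x_n|\geq1$ are at $y_n/t$ and $y_{n+1}/t$. Its average is therefore the
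sum of the values of $(1-tx_n/y)x_n^eJ_n$ at $x_n=y/t$, for $y=y_n$ and
$y=y_{n+1}$. After cancellation these two values are
\[
 t^{-e-1}\frac{1-tv}{1-v}\,s_n\bigl(y_{n+1}^eJ_{n-1}\bigr)
 \qquad\text{and}\qquad
 -t^{-e-1}\frac{1-t}{1-v}\,y_{n+1}^eJ_{n-1},
\]
where $J_{n-1}=J_{n-1}(x_1,\ldots,x_{n-1};y_1,\ldots,y_n)$ and $s_n$ acts on
$y$. With $h'=(h_1,\ldots,h_{n-1})$, we get
\[
 \mathsf I_n\HL^\circ_h
 =t^{\pp{-h_n}}\,T_n^-\bigl(y_{n+1}^e\,\mathsf I_{n-1}\HL^\circ_{h'}\bigr).
\]
On the other hand, $\HL_{(h,0)}=\tau_n\HL_{(h',0,h_n)}$. By \eqref{eq:tauT} and
Lemma~\ref{lem:basic}(b), this says that
$\HL^\circ_{(h,0)}=T_n^-(y_{n+1}^e\HL^\circ_{(h',0)})$. The inductive
hypothesis completes the proof.
\end{proof}

\section{A Constant Term Formula}
\label{sec:trace}

We return to the notation $m,n,L,A$ of Section~\ref{sec:words}. We use
variables $z_i$ for $0\leq i\leq n$ and $x_j$ for $1\leq j\leq n$. Let $c_j$
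and $c'_j$ be the fractional parts of $jm-L$ and $jm$. Since $m$ is irrational,
both lie in the \emph{open} interval $(0,1)$. Define
\begin{align*}
 B={}&\frac{(z_0\cdots z_n)^{L-m}}{(x_1\cdots x_n)^{L}}
  \prod_{j}\Bigl(\frac{z_{j-1}}{x_j}\Bigr)^{c_j}
  \Bigl(\frac{x_j}{z_j}\Bigr)^{c'_j}\Bigl(1-\frac{z_j}{x_j}\Bigr)\\
 &\times\prod_{j<i}\Bigl(1-\frac{z_i}{x_j}\Bigr)\Bigl(1-\frac{qtx_j}{z_i}\Bigr)
  \prod_{j>i+1}\frac{z_i}{x_j}\Bigl(1-\frac{qx_j}{z_i}\Bigr)
  \Bigl(1-\frac{tx_j}{z_i}\Bigr),\\
 G_{q,t}={}&(1-t)^nB\prod_j\Bigl(1-\frac{qx_j}{z_{j-1}}\Bigr),\\
 D={}&\prod_{i,j}\Bigl(1-\frac{z_i}{x_j}\Bigr)\Bigl(1-\frac{qx_j}{z_i}\Bigr)
  \Bigl(1-\frac{tx_j}{z_i}\Bigr).
\end{align*}
The total exponent of each variable in the leading monomial factors of $B$ is
an integer, so $B$ is a Laurent polynomial. Both $B$ and $D$ are symmetric in
$q$ and $t$. Let $\delta(x)=\prod_{i<j}(x_j-x_i)$, and define $\delta(z)$
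likewise. Let $\Omega_b(z)$ be the part of degree $b$ in
$\prod_{\alpha=1}^k\prod_i(1-X_\alpha z_i)^{-1}$.

\begin{theorem}\label{thm:CT}
Let $0<q,t<\varrho<1$, and let $\CT$ be the average over $|x_j|=1$,
$|z_i|=\varrho$. Then
\[
 (qt)^AF_{m,a,b}(X;1/q,1/t)
 =\CT\ \Omega_b(z)\,
 \frac{x_1\cdots x_n\,\delta(x)\delta(z)}{(z_0\cdots z_n)^n\,D}\;G_{q,t}.
\]
\end{theorem}

\begin{proof}
Let $V$ be the span of the $\HL_h(x)$ with $h_j\in jm+\Z$. Let $V'$ be the span
of the $\HL_g(z)$ with $g_i\in(i+1)m+\Z$. Define $\iota:V\to V'$ and
$\rho:V'\to V$ by
\[
 \iota\,\HL_h=t^{\sum_j\pp{L-h_j}}\HL_{(h,L)},\qquad
 \rho\,\HL_{(m,h_1+m,\ldots,h_n+m)}=q^{\sum_j\fl{h_j}}\HL_h
 \quad\text{if all }h_j>0,
\]
with $\rho$ vanishing on all other basis elements. The operator
$M=\rho\,\Omega_b\,\iota$ on $V$ preserves degree. Its image lies in the span
of the $\HL_h$ with positive $h$, which is finite-dimensional in each degree.
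By Lemma~\ref{lem:basic}(d), the sum of the diagonal entries of $M$ in each
degree is the same in the basis $\HL_h$ as in the monomial basis. We compute
the total in both ways.

\medskip\noindent\textbf{Step 1.} Given positive $h$, define $u$ and $g$ by
\eqref{eq:ug}. By Lemma~\ref{lem:pieri}, the coefficient of $\HL_g$ in
$\Omega_b\HL_u$ is a sum over chains $u=u^0\leq\cdots\leq u^k=g$. Such chains
exist only if $h$ comes from a word $w\in\D_m(a,b)$. Give the label $\alpha$ to
the cells between $u^{\alpha-1}$ and $u^\alpha$. This identifies the chains
with the labelings $\ell$ of $w$. The weight of a chain is $X^\ell$ times $t$
to the power $\sum_\alpha\ov(u^{\alpha-1},u^\alpha)$.

Consider a pair $(c,j)$ counted by $\ov(u,g)$, where $c$ has label $\alpha$.
The cell $c$ contains exactly one point $v$ of $u_j+\Z$, and $v$ lies in column
$j$. The pair is counted by $\ov(u^{\alpha-1},u^\alpha)$ unless column $j$ has
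a cell just below $v$ with label greater than $\alpha$, or a cell just above
$v$ with label less than $\alpha$. These two events exclude each other. Over
all $(c,j)$, their occurrences are exactly the pairs counted by
$\inv(w,\ell)$. So the exponent of $t$ is $\ov(u,g)-\inv(w,\ell)$. By
Lemma~\ref{lem:stats}, the diagonal entries of $M$ sum to
$(qt)^AF_{m,a,b}(X;1/q,1/t)$.

\medskip\noindent\textbf{Step 2.} By Lemmas~\ref{lem:basic}(a),
\ref{lem:insert} and~\ref{lem:delete},
\begin{align*}
 (\iota\phi)(z)&=\CT_x\ \phi(x)\,z_n^L\prod_j(z_{j-1}/x_j)^{L+c_j}\,
   J_n(x;z_0,\ldots,z_n),\\
 (\rho\psi)(y)&=\CT_z\ \psi(z)\,(z_0\cdots z_n)^{-m}\prod_j(y_j/z_j)^{c'_j}\,
   K(z;0,qy_1,\ldots,qy_n).
\end{align*}
Since $K$ is homogeneous of degree zero, we may take $|z_i|=\varrho$ and
$|y_j|=1$ in the second line. So $M$ is an integral operator. After removing
the fixed monomial $\prod_j(y_j/x_j)^{c'_j}$, its kernel is analytic near the
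torus $|x_j|=|y_j|=1$ and has an absolutely convergent Laurent expansion there.
The sum of the diagonal entries in the monomial basis is therefore the average
of the kernel at $y=x$.

\medskip\noindent\textbf{Step 3.} The factors $\Delta_t(z)$ cancel in the
product of the two kernels, and
\[
 J_n(x;z)K(z;0,qx)=
 \frac{\Delta(x)\Delta(z)\prod_j\bigl((1-t)x_j/z_{j-1}\bigr)
   \prod_{j<i}(1-qtx_j/z_i)}
 {\prod_{j>i}(1-z_i/x_j)\prod_{j\leq i}(1-qx_j/z_i)
   \prod_{j\leq i+1}(1-tx_j/z_i)}.
\]
Multiplying by the monomials in Step~2, taken at $y=x$, gives
$\Delta(x)\Delta(z)\prod_{j>i}(x_j/z_i)\cdot G_{q,t}/D$. Finally,
\[
 \Delta(x)\Delta(z)\prod_{j>i}\frac{x_j}{z_i}
 =\frac{x_1\cdots x_n\,\delta(x)\delta(z)}{(z_0\cdots z_n)^n}.\qedhere
\]
\end{proof}

\section{Exchanging $q$ and $t$}
\label{sec:sym}

\subsection{Strategy}

Let $\Alt$ denote the signed sum over all permutations of the $z_i$ and all
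permutations of the $x_j$. The torus in Theorem~\ref{thm:CT} is invariant under
these permutations. The factor multiplying $G_{q,t}$ is antisymmetric under
them, and it is symmetric in $q$ and $t$. So the constant term depends on
$G_{q,t}$ only through $\Alt G_{q,t}$. Theorem~\ref{thm:labeled} is therefore a
consequence of the following identity, in which $q$ and $t$ are again
indeterminates.

\begin{theorem}\label{thm:alt}
The Laurent polynomial $\Phi=\Alt(G_{q,t}-G_{t,q})$ is zero.
\end{theorem}

We will show that $\Phi$ has more zeros than its degrees allow. Write the
variables in a row as
\[
 z_0,\ x_1,\ z_1,\ \ldots,\ x_n,\ z_n.
\]
The terms of $\Alt$ correspond to the \textbf{arrangements} of the variables in
such a row, with the two kinds alternating. Let $p(\cdot)$ denote the position
in the row. Suppose that values are substituted for one variable $z$ and one
variable $x$. The factors of $G_{q,t}$ show that a term of $\Alt G_{q,t}$ can
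be nonzero only if it obeys the following rules:
\begin{equation}\label{eq:rules}
\begin{aligned}
 z=x&\ \Longrightarrow\ p(x)-p(z)\geq1, &\qquad
 z=qx&\ \Longrightarrow\ p(z)-p(x)\geq1,\\
 z=qtx&\ \Longrightarrow\ p(x)-p(z)\geq-1, &
 z=tx&\ \Longrightarrow\ p(z)-p(x)\geq-1.
\end{aligned}
\end{equation}
For $\Alt G_{t,q}$, the two bounds in the right column are exchanged.

\subsection{Zeros and Degrees}

\begin{lemma}\label{lem:wheel}
Let $z,z'$ be two of the $z_i$, and let $x,x'$ be two of the $x_j$. Then $\Phi$
vanishes when $(z,x,z',x')$ is $(y,y,qy,y/t)$ or $(y,y,ty,y/q)$.
\end{lemma}

\begin{proof}
In the first case $z=x$, $z'=qx$, $z'=qtx'$ and $z=tx'$. For a nonzero term,
the four differences
\[
 p(x)-p(z),\quad p(z')-p(x),\quad p(x')-p(z'),\quad p(z)-p(x')
\]
are at least $1,1,-1,-1$ for $G_{q,t}$, and at least $1,-1,-1,1$ for
$G_{t,q}$. They sum to zero, so all the bounds are attained. This forces
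$p(x)=p(x')$ or $p(z)=p(z')$, which is impossible. The second case follows by
exchanging $q$ and $t$.
\end{proof}

A \textbf{string} is a finite run of consecutive assignments from the list
\[
 \ldots,\quad z=y,\quad x=y,\quad z=qy,\quad x=qy,\quad z=q^2y,\quad\ldots,
\]
made to distinct variables of the indicated kinds. By antisymmetry, whether
$\Phi$ vanishes on a string does not depend on which variables are used.

\begin{lemma}\label{lem:full}
The polynomial $\Phi$ vanishes on any string that uses all $2n+1$ variables.
\end{lemma}

\begin{proof}
After rescaling $y$, the $z$-values are $q^iy$ for $0\leq i\leq n$ and the
$x$-values are $q^iy$ for $0\leq i<n$. Call the corresponding variables
$z^{(i)}$ and $x^{(i)}$. In a nonzero term of either $\Alt G_{q,t}$ or
$\Alt G_{t,q}$, the rules \eqref{eq:rules} give
\[
 p(z^{(i)})<p(x^{(i)})\leq p(z^{(i+1)})+1\qquad(0\leq i<n).
\]
The last position holds a $z$-variable, which must be $z^{(n)}$. Let $x^{(i)}$
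be next to last. If $i<n-1$, then $z^{(i+1)}$ immediately precedes $x^{(i)}$,
and no position after it is available for $x^{(i+1)}$. So $i=n-1$. Delete the
last two variables and repeat. The only arrangement that can contribute is
$z^{(0)},x^{(0)},z^{(1)},\ldots,z^{(n)}$. In it $x_j=z_{j-1}$ for all $j$, so
$G_{q,t}$ and $G_{t,q}$ both equal $(1-q)^n(1-t)^nB$.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $Y$ be a nonempty proper subset of the variables, containing $\alpha$ of
the $z_i$ and $\beta$ of the $x_j$. Put
\[
 \theta=\alpha(L-m)-\beta L,\qquad \mu=\alpha(n-\beta)+\beta(n+1-\alpha).
\]
Then every monomial of $\Phi$ has total degree in $Y$ strictly between
$\theta-\mu$ and $\theta+\mu$.
\end{lemma}

\begin{proof}
Fix an arrangement. The first factor of $B$ has degree $\theta$ in $Y$. Up to a
scalar, the rest of $G_{q,t}$ is a product of one factor for each pair $(z,x)$,
and this factor is a combination of powers of $z/x$. For a nonadjacent pair,
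the exponents lie in $\{-1,0,1\}$. For an adjacent pair they are $c_j$ and
$c_j-1$, or $-c'_j$ and $1-c'_j$, so they lie in $(-1,1)$. Only the pairs with
exactly one member in $Y$ affect the degree. There are $\mu$ of these, and at
least one is adjacent. The same argument applies to $G_{t,q}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alt}}

Suppose that $\Phi\neq0$. Then $\Phi$ does not vanish on a string of length
one. Choose a longest string on which it does not vanish. Let $Y$ be the set of
variables used, with $\alpha,\beta,\mu$ as in Lemma~\ref{lem:degree}. By
Lemma~\ref{lem:full}, $Y$ is a proper subset. The substitution gives a nonzero
Laurent polynomial $\Phi_Y$ over $\Q(q,t)$, in $y$ and the variables outside
$Y$.

Let $z'$ be a $z$-variable outside $Y$. We claim that $\Phi_Y$ vanishes when
$z'$ takes any of $2\beta$ distinct values, each a nonzero constant times $y$.
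We may assume $\beta\geq1$.
\begin{itemize}
\item If $v$ is an $x$-value of the string, then setting $z'=v$ or $z'=qv$
either repeats a $z$-value or lengthens the string. So $\Phi_Y$ vanishes, by
antisymmetry or by maximality. This gives $\beta+1$ values.
\item If $x=v/q$, $z=v$, $x=v$ are consecutive in the string, then $\Phi_Y$
vanishes at $z'=tv$ by Lemma~\ref{lem:wheel}. This gives $\beta-1$ further
values.
\end{itemize}
In the same way, each $x$-variable $x'$ outside $Y$ has $2\alpha$ such values.
When $\alpha\geq1$, these are $v/q$ and $v$ for the $z$-values $v$ of the
string, together with $v/t$ for each consecutive triple $z=v$, $x=v$, $z=qv$.

Hence $\Phi_Y$ is divisible by a product of
$2\beta(n+1-\alpha)+2\alpha(n-\beta)=2\mu$ pairwise coprime linear forms, each
involving $y$ and one other variable. The largest and smallest exponents of $y$
in $\Phi_Y$ therefore differ by at least $2\mu$. By Lemma~\ref{lem:degree},
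they differ by less than $2\mu$. This contradiction proves
Theorem~\ref{thm:alt}, and with it Theorems~\ref{thm:labeled}
and~\ref{thm:main}.\qed

\section{The $q,t$-Rectangle Numbers}
\label{sec:rect}

Fix $a,b\geq1$, with $d,a',b'$ as in Theorem~\ref{thm:rect}. Choose an
irrational $m$ slightly larger than $b/a$. Then
$\D_m(a,b)=\D_{b,-a}(a,b)$, $0<L<1$, and $A=(ab-a-b+d)/2$. For a Dyck word $w$,
let $\ret(w)$ be the number of steps of $(b,-a)$-level zero.

\subsection{Reduction to Dyck Words}

\begin{prop}\label{prop:rect}
We have
\[
 S_{a,b}(q,t)=(a'+b')\sum_{w\in\D_{b,-a}(a,b)}
 \frac{[d]_{1/t}}{[\ret(w)]_{1/t}}\;q^{\area(w)}t^{\sigma(w)}.
\]
\end{prop}

\begin{proof}
Define the \textbf{height} of a point on a path to be its $(b',-a')$-level
minus the least such level on the path. The \textbf{profile} of a word records
the numbers $\nu_x$ of north steps and $\eta_x$ of east steps that end at each
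height $x$. Cyclic rotation preserves the profile. The Dyck words are those
that start at height $0$, and for them $\ret=\eta_0$.

\medskip\noindent\textbf{Step 1.} Summing over the north steps gives
\[
 a'\,\area^*(w)=b'\binom a2-(\text{sum of the starting heights of the north steps}).
\]
So $\area^*$ depends only on the profile.

Let $w'$ be the word obtained by sorting the steps of $w$ by decreasing
$m$-level. It is a rotation of $\sw_{b,-a}(w)$, and we claim that it is a Dyck
word. A prefix of $w'$ consists of the steps of $w$ that end above some nonzero
threshold. If the threshold is positive, these steps form runs that start below
it and end above it, so their total $m$-weight is nonnegative. If it is
negative, the other steps form runs of negative weight, while $w$ has weight
$L>0$. This proves the claim. Hence
$\area^*(\sw_{b,-a}(w))=\area(w')=\sigma(w)$.

Let $\omega_x$ be the subword of $w$ formed by the steps ending at height $x$.
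Then $\sigma(w)$ is a function of the profile plus the total number of pairs in
which $\N$ precedes $\E$ within the same $\omega_x$.

\medskip\noindent\textbf{Step 2.} Fix a profile that occurs, and let $t>0$ be
real with $t\neq1$. Let $W(x_0)$ be the sum of $t^{\sigma(w)}$ over the words
with this profile that start at height $x_0$. Such a word is recovered from the
$\omega_x$ by reading backward from $x_0$. By the usual description of Eulerian
tours~\cite{BEST}, a family $(\omega_x)$ with the prescribed contents arises
exactly when following the first steps of the $\omega_x$ backward leads from
every occurring height $x\neq x_0$ to $x_0$.

Weight each possible $\omega_x$ by $t$ to the number of its pairs with $\N$
before $\E$. The fractions of the total weight carried by the words beginning
with $\N$ and with $\E$ are
\[
 \frac{t^{\eta_x}[\nu_x]_t}{[\nu_x+\eta_x]_t}\qquad\text{and}\qquad
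 \frac{[\eta_x]_t}{[\nu_x+\eta_x]_t}.
\]
These are the probabilities of the moves $x\to x-b'$ and $x\to x+a'$ in an
irreducible Markov chain on the occurring heights. Up to a factor independent
of $x_0$, the sum $W(x_0)$ is the total weight of the spanning trees of this
chain directed toward $x_0$. By the Markov chain tree theorem~\cite{AT}, $W$ is
proportional to the stationary distribution.

\medskip\noindent\textbf{Step 3.} Put $H(x)=\sum_{k\geq0}\eta_{x+kb'}$ for
$x\in\Z$. Then
\[
 \eta_x=H(x)-H(x+b'),\qquad \nu_x=H(x-a')-H(x).
\]
For the second equation, note that the path leaves each height as often as it
arrives there, so $\nu_x+\eta_x=\nu_{x+b'}+\eta_{x-a'}$. This makes the
difference of the two sides periodic modulo $b'$, and the difference vanishes
for large $x$.

For very negative $x$, the function $H$ has the coprime periods $a'$ and $b'$,
so it is constant. Its sum over $b'$ consecutive such $x$ is $b$, so the
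constant is $d$. Since $\nu_x=0$ for $x\leq0$, also $H(0)=d$. Define
\[
 \pi(x)=t^{H(x+b')}[\nu_x+\eta_x]_t=\frac{t^{H(x+b')}-t^{H(x-a')}}{1-t}.
\]
Under this measure the flows into $x$ from $x+b'$ and from $x-a'$ are
\[
 \frac{t^{H(x+b')}-t^{H(x+b'-a')}}{1-t}\qquad\text{and}\qquad
 \frac{t^{H(x+b'-a')}-t^{H(x-a')}}{1-t}.
\]
They sum to $\pi(x)$, so $\pi$ is stationary. The sum of all $\pi(x)$
telescopes to $(a'+b')[d]_t$, and $\pi(0)=t^{d-\eta_0}[\eta_0]_t$. Therefore
\[
 \sum_xW(x)=(a'+b')\frac{[d]_{1/t}}{[\eta_0]_{1/t}}\,W(0).
\]
Multiply by $q^{\area^*}$ and sum over profiles.
\end{proof}

\subsection{Joint Symmetry and Nabla}

For a symmetric function $f$ of degree $d$, let $f_{b',a'}$ denote
$f[-MX^{b',a'}]\cdot1$, in the notation of~\cite{BHMPS,QZ} for the action of
the elliptic Hall algebra. We use the following known facts; see
\cite[\S2]{QZ} for the conventions.
\begin{itemize}
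\item[(i)] The map $f\mapsto f_{b',a'}$ is $\Q(q,t)$-linear and, by its
construction, commutes with the exchange of $q$ and $t$. Also
$f_{k,1}=\nabla^kf$~\cite{BHMPS}.
\item[(ii)] The functions $E_{d,j}$ of~\cite{GH} satisfy
$(-1)^{d-1}p_d=\sum_{j=1}^d([d]_q/[j]_q)E_{d,j}$~\cite{CL}.
\item[(iii)] The compositional shuffle theorem, conjectured in~\cite{BGLX} and
proved in~\cite{Mel}, gives
\[
 \langle(E_{d,j})_{b',a'},s_{(1^a)}\rangle
 =\sum_{w\in\D_{b,-a}(a,b),\ \ret(w)=j}q^{\dinv(w)}t^{A-\area(w)}.
\]
\end{itemize}
In these sources, $\dinv$ counts the cells above the path with
$\mathrm{arm}/(\mathrm{leg}+1)\leq b/a<(\mathrm{arm}+1)/\mathrm{leg}$. This
agrees with our definition. Such a cell is a pair of an east step and a later
north step, separated by $\mathrm{arm}$ east steps and $\mathrm{leg}$ north
steps. Their intervals of levels meet exactly when
$-m\leq m\cdot\mathrm{leg}-\mathrm{arm}\leq1$.

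\begin{proof}[Proof of Theorem~\ref{thm:rect}(a) and (b)]
By Lemma~\ref{lem:stats}, $\dinv(w)=A-\sigma(w)$. Combine
Proposition~\ref{prop:rect} with (ii) and (iii), with $q$ and $t$ exchanged as
(i) allows. This gives
\begin{equation}\label{eq:Sp}
 (qt)^AS_{a,b}(1/q,1/t)
 =(a'+b')(-1)^{d-1}\langle(p_d)_{b',a'},s_{(1^a)}\rangle .
\end{equation}
Both assertions now follow from (i).
\end{proof}

\subsection{The Specialization $t=1/q$}

The function $Q_{b,a}\cdot(-1)^a$ of~\cite{BGLX} is $f_{b',a'}$ for
$f=\sum_{j=0}^{d-1}(-qt)^{-j}s_{(j+1,1^{d-1-j})}$. Garsia, Leven, Wallach and
Xin~\cite{GLWX} proved that
\begin{equation}\label{eq:GLWX}
 q^A\,Q_{b,a}\cdot(-1)^a\big|_{t=1/q}=\frac{[d]_q}{[b]_q}\,e_a\bigl[X[b]_q\bigr].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rect}(c)]
The functions indexed by compositions in Mellit's theorem span the symmetric
functions of degree $d$ over $\Q(q)$, and their images have coefficients
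polynomial in $q$ and $t$. So each $(s_\lambda)_{b',a'}$ has coefficients in
$\Q(q)[t]$, and we may set $t=1/q$ term by term. At $qt=1$ the function $f$
above becomes $(-1)^{d-1}p_d$. By part (a), \eqref{eq:Sp} and \eqref{eq:GLWX},
\[
 q^AS_{a,b}(q,1/q)=(a'+b')\frac{[d]_q}{[b]_q}\qbin{a+b-1}{a}{q}
 =\frac{a'+b'}{[a'+b']_{q^d}}\qbin{a+b}{a}{q}.\qedhere
\]
\end{proof}

When $d=1$, Proposition~\ref{prop:rect} reads $S_{a,b}=(a+b)C_{b,-a,a,b}$. So
part (c) contains Conjecture~6.6 of~\cite{ALW}, a case that already follows
from~\cite{GLWX,Mel}, as well as Conjectures~6.7 and~6.8.

\end{document}
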